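# Wave attractors at vanishing viscosity: endpoint Besov estimates and the Ogilvie–Lin dissipation law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ogilvie and Lin conjectured that when a periodically forced rotating or stratified fluid has a wave attractor, its rate of dissipation tends to a nonzero limit as the viscosity $\nu$ tends to zero. We prove this for the linearized equations with no-slip walls, generic forcing and Morse–Smale rays. The containers may be planar, with corners and holes, or three-dimensional and axisymmetric. In the second case we fix the azimuthal number and exclude locally finitely many frequencies. We verify the hypothesis for a rotating spherical shell, and we also treat an open set of three-dimensional stratified tanks with no symmetry assumption. The main tool is an endpoint Besov estimate that is uniform in $\nu$ up to the boundary. It also gives the inviscid limit, the sharp resolvent bound $\nu^{-1/3}$, and relaxation in time $\nu^{-1/3}$.

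## 1. Introduction

### 1.1. The problem

Let $\Omega\subset\mathbb R^n$, $n=2,3$, be a bounded Lipschitz domain, and let $e$ be the vertical unit vector. We consider
$$
\begin{aligned}
&\text{stratified:}&&\partial_tu+\nabla p=\nu\Delta u+\theta e-ife^{-i\omega t},\qquad \partial_t\theta=-u\cdot e,\\
&\text{rotating:}&&\partial_tu+\nabla p=\nu\Delta u-e\times u-ife^{-i\omega t},
\end{aligned}\tag{1}
$$
with $\operatorname{div}u=0$ and $u|_{\partial\Omega}=0$. For $\nu=0$ only the normal component of $u$ vanishes on the boundary.

Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the divergence-free fields in $C_c^\infty(\Omega;\mathbb C^n)$. Let $\Pi$ be the orthogonal projection onto $H$. Put $\mathcal H=V$ if $\nu>0$ and $\mathcal H=H$ if $\nu=0$. Unmarked norms and inner products are those of $L^2$, linear in the first argument.

Time-harmonic solutions of (1) correspond to $u\in\mathcal H$ with
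$$
\ell(u,v):=\langle M_\omega u,v\rangle+i\nu\langle\nabla u,\nabla v\rangle=\langle f,v\rangle\qquad(v\in\mathcal H),\tag{2}
$$
where
$$
M_\omega=\omega I-\omega^{-1}e\otimes e\quad\text{(stratified)},\qquad M_\omega=\omega I+i\,e\times{}\quad\text{(rotating)}.
$$
If $\omega\ne0$ and $\operatorname{Im}\omega\ge0$, then
$$
\operatorname{Im}\ell(u,u)\ge\operatorname{Im}\omega\,\|u\|^2+\nu\|\nabla u\|^2.\tag{3}
$$
So (2) has a unique solution $u=R(\omega,\nu)f$ whenever also $\nu+\operatorname{Im}\omega>0$.

Fix $\lambda\in(0,1)$ and write
$$
M=M_\lambda,\qquad u_\nu=R(\lambda,\nu)f,\qquad D_\nu(f)=\nu\|\nabla u_\nu\|^2=\operatorname{Im}\langle f,u_\nu\rangle .
$$
The quantity $D_\nu$ is the dissipation rate. A real $\omega$ is an *eigenfrequency* if $\Pi M_\omega$ has a kernel in $H$.

### 1.2. Previous results

The conjecture that $D_\nu$ has a nonzero limit is due to Ogilvie and Lin [OL], who were studying tides in planets. Ogilvie [O] derived it by formal matched asymptotics for a planar model. The closest rigorous results are as follows.

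* **Models without boundary.** Colin de Verdière and Saint-Raymond [CS] and Dyatlov and Zworski [DZ] proved inviscid limiting absorption principles. Wang [W] gave radial estimates at the critical Besov regularity. Frantz and Wrochna [FW] proved the inviscid limit on closed manifolds, in Sobolev spaces away from the endpoint.
* **Boundary, no viscosity.** Dyatlov, Wang and Zworski [DWZ] proved limiting absorption for smooth planar Morse–Smale domains with exactly four characteristic points. Li [L] allowed characteristic corners.
* **Boundary and viscosity.** For the domains of [DWZ] with real-analytic boundary, Jézéquel and Wang [JW] proved invertibility in a fixed complex neighbourhood of $\lambda$. Their uniform estimates hold on a complex deformation of $\Omega$. They leave open the viscosity limit on $\Omega$ itself, the smooth case, and the evolution problem. They identify the boundary layers at characteristic points as a major difficulty.

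I know of no earlier proof of the dissipation law in a container with walls, and of no limiting absorption principle for the spherical shell, even without viscosity.

### 1.3. Hypotheses

Given an indefinite real symmetric $2\times2$ matrix $M$, choose linear *ray coordinates* $x,y$ such that $Mv\cdot v=2x(v)y(v)$. Consider a planar open set bounded by finitely many disjoint, piecewise $C^\infty$ Jordan curves.

A boundary point is *singular* if it is a corner, or if it is *critical*, meaning that its tangent is parallel to a coordinate axis. We assume that the curvature is nonzero at critical points. We also assume that at each corner one side has finite positive slope $dy/dx$ and the other has finite negative slope.

A *chord* is a segment parallel to a coordinate axis, with endpoints on the boundary and interior in the open set. Exactly two chords end at each nonsingular boundary point. A *ray* is a maximal chain of chords joined at nonsingular points. The set is **Morse–Smale** if:

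1. no ray has two singular endpoints;
2. there are finitely many closed rays, and their return maps have derivative different from $1$;
3. every infinite end of a ray converges to a closed ray.

This class contains the domains of [DWZ]. It also allows trapezoids, non-convex walls and holes.

In any dimension, an **escape field** is a smooth real vector field $X$ whose flow preserves $\Omega$ and which satisfies, for some smooth real function $\phi$,
$$
\dot M+\phi M>0\ \text{ on }\overline\Omega,\qquad \dot M:=M\,DX+DX^TM-(\operatorname{div}X)M .\tag{4}
$$

We treat three settings.

**(I)** The fluid is stratified, $n=2$, and $\Omega$ is Morse–Smale.

**(II)** The fluid is rotating, and $\Omega\subset\mathbb R^3$ is smooth and invariant under rotations about the axis $\mathbb Re$. Its section by a plane through the axis is Morse–Smale for $M'=\lambda I-\lambda^{-1}e_r\otimes e_r$, where $e_r$ is a horizontal unit vector in that plane. These rays make the angle $\arcsin\lambda$ with the axis. We fix $m\in\mathbb Z$ and restrict $H$ and $V$ to fields whose cylindrical components are proportional to $e^{im\varphi}$.

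**(III)** The fluid is stratified, and $\Omega\subset\mathbb R^3$ is smooth and has an escape field.

### 1.4. Results

Let $\mathcal B$ be the space of restrictions to $\Omega$ of fields in $B^{1/2}_{2,1}(\mathbb R^n)$. It contains $H^s(\Omega)$ for $s>1/2$. The dual norm $\|u\|_{\mathcal B^*}$ is equivalent to the $B^{-1/2}_{2,\infty}$ norm of the extension of $u$ by zero.

**Theorem 1.** *Assume (I), (II) or (III). There are only finitely many eigenfrequencies near $\lambda$, and none in case (I). Suppose that $\lambda$ is not an eigenfrequency. Then there are $r,c,C>0$ such that the following hold, with*
$$
\mathcal U=\{(\omega,\nu):|\omega-\lambda|\le r,\ \operatorname{Im}\omega\ge0,\ 0\le\nu\le1\}.
$$

**(a) Endpoint estimate.** *If $(\omega,\nu)\in\mathcal U$ and $\nu+\operatorname{Im}\omega>0$, then $u=R(\omega,\nu)f$ satisfies*
$$
\|u\|_{\mathcal B^*}+(\nu^{1/3}+\operatorname{Im}\omega)^{1/2}\|u\|+\nu^{1/2}\|\nabla u\|\le C\|f\|_{\mathcal B}.
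$$

**(b) Inviscid limit.** *For $f,g\in\mathcal B$, the function $\langle R(\omega,\nu)f,g\rangle$ extends continuously to $\mathcal U$. In particular $u_\nu\to R(\lambda+i0,0)f$ in the weak-star topology of $\mathcal B^*$, and the inviscid spectrum is absolutely continuous near $\lambda$.*

**(c) Dissipation law.** *For $f\in\mathcal B$,*
$$
\lim_{\nu\to0}D_\nu(f)=D_0(f):=-\operatorname{Im}\langle R(\lambda+i0,0)f,f\rangle .
$$
*The limit is strictly positive outside a proper closed subspace of $\mathcal B$. For $f\in H^1(\Omega)$, it vanishes exactly when the inviscid equation has a solution in $H$.*

**(d) Resolvent.** *For $0<\nu\le1$,*
$$
c\nu^{-1/3}\le\|R(\lambda,\nu)\|_{L^2\to L^2}\le C\nu^{-1/3}.
$$
*Unique solvability and the upper bound hold for all $|\omega-\lambda|\le r$ with $\operatorname{Im}\omega\ge-c\nu^{1/3}$.*

**(e) Evolution.** *Let $0<\nu\le1$ and $\omega=\lambda$. Let $U(t)$, equal to $(u,\theta)$ or to $u$, solve (1) with $U(0)=0$, and let $e^{-i\lambda t}U_\lambda$ be the time-harmonic solution. Then*
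$$
\|U(t)\|^2\le C\min(1+t,\nu^{-1/3})\|f\|_{\mathcal B}^2,\qquad
\|U(t)-e^{-i\lambda t}U_\lambda\|^2\le C\Big(1+\frac{\nu^{-2/3}}t\Big)\|f\|_{\mathcal B}^2 .
$$

The three-dimensional hypotheses can be verified.

**Theorem 2.** **(a)** *The spherical shell with radii $\frac12$ and $1$ satisfies (II) for every $\lambda\in[0.56,0.57]$. Hence, for each $m$, conclusions (a)–(e) hold at all but finitely many of these frequencies.*

**(b)** *For every $\lambda\in(0,1)$, a nonempty $C^2$-open set of smooth domains satisfies (III).*

In the plane we obtain the exact size of the response, and a result with no dynamical hypothesis.

**Theorem 3.** **(a)** *In case (I), for all $f\in H^1(\Omega)$ outside a closed hyperplane,*
$$
\|u_\nu\|^2\asymp\nu^{-1/3},\qquad \|\nabla u_\nu\|^2\asymp\nu^{-1}\qquad(\nu\to0).
$$

**(b)** *Let $\Omega\subset\mathbb R^2$ be any smooth convex domain with positive curvature. For almost every $\lambda\in(0,1)$, one of two alternatives holds. Either $\Omega$ is Morse–Smale, or for every $f\in C^\infty(\overline\Omega)$ there is a smooth inviscid solution $w_f$ with*
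$$
D_\nu(f)=O(\nu^{1/2}),\qquad \langle u_\nu-w_f,g\rangle=O(\nu^{1/2})\quad\text{for each }g\in C^\infty(\overline\Omega).
$$

For the forces in Theorem 3(a), Theorem 1(e) shows that the time needed to build the periodic response is of exact order $\nu^{-1/3}$.

We do not construct the shear layer profile of [O]. In (II), the constants depend on $m$. For analytic boundaries, the eigenvalue-free region of [JW] is larger than ours.

**Method.** The flow of an escape field preserves incompressibility and the no-slip condition, and it distorts the viscous form by bounded factors. We can therefore apply Mourre's differential inequality [M] to the whole form (2). No boundary layer has to be constructed for Theorem 1.

Besov and dissipative versions of Mourre's method appear in [JP] and [R]. Our planar escape fields are a real counterpart of the complex deformation in [JW], which is also built from an escape function on the boundary.

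## 2. Morse–Smale rays give an escape field

For $X=a\partial_x+b\partial_y$, direct computation gives
$$
\dot Mv\cdot v=2a_y\,y(v)^2+2b_x\,x(v)^2 .\tag{5}
$$

**Proposition 4.** *A Morse–Smale set $\Omega$ has a smooth field $X$ whose flow preserves $\Omega$ and which satisfies $a_y>0$ and $b_x>0$ on $\overline\Omega$.*

*Proof.* Let $E$ be the compact space obtained by cutting $\partial\Omega$ at its corners, so that each corner appears twice. Let $t=(x',y')$ be the positively oriented unit tangent. We first find the boundary values $X=\beta t$, with $\beta:E\to\mathbb R$.

For a chord from $p$ to $p'$ with direction $\tau\in\{\pm\partial_x,\pm\partial_y\}$, put $\eta=M\tau\cdot t(p)$ and $\eta'=M\tau\cdot t(p')$. We require
$$
\eta'\beta(p')-\eta\beta(p)>0 .\tag{6}
$$
For $\tau=\partial_y$ this says $a(p')>a(p)$. For $\tau=\partial_x$ it says $b(p')>b(p)$. We also impose finitely many sign conditions.

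* **(S1)** At a critical point, $\beta x''y'>0$ if $x'=0$, and $\beta y''x'>0$ if $y'=0$.
* **(S2)** At a corner, $\beta t$ points away from the corner on the side of positive slope, and towards it on the other side.
* **(S3)** For each chord starting at a corner, $\eta'\beta(p')>0$.

*Step 1: a bounded Borel solution.* Orient a ray, with vertices $p_j$ and directions $\tau_j$ from $p_j$ to $p_{j+1}$. At a nonsingular vertex, $M\tau_{j-1}\cdot t$ and $M\tau_j\cdot t$ have the same sign, because $\tau_{j-1}$ points out of $\Omega$ and $\tau_j$ points into it. We can therefore choose $k_j>0$ such that
$$
\eta_j:=k_jM\tau_j\cdot t(p_j)=k_{j-1}M\tau_{j-1}\cdot t(p_j).
$$
Condition (6) says that $\eta_j\beta(p_j)$ is strictly increasing.

For neighbouring rays, $|dp_j/dp_i|=|\eta_i/\eta_j|$. Hence $|\eta_j|$ grows exponentially along any end that converges to a hyperbolic closed ray. There are three kinds of rays.

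On a closed ray with $N$ chords, choose the orientation for which $\eta_{j+N}=\mu\eta_j$ with $\mu>1$. Set $\eta_j\beta(p_j)=\mu^{j/N}$.

On each of the finitely many rays starting at a singular point $p_0$, set $\eta_j\beta(p_j)=j$ for $j\ge1$. At the singular points choose $\beta$ with the signs (S1) and (S2), and so small that $|\eta_0\beta(p_0)|<1$ for all these rays.

On every other ray, normalize $\sum_{j\in\mathbb Z}|\eta_j|^{-1}=1$ and set
$$
\eta_j\beta(p_j)=\sum_{i<j}|\eta_i|^{-1}-\sum_{i>j}|\eta_i|^{-1}.
$$
This does not depend on the indexing or the orientation, and it gives $|\beta|\le1$. The vertices of such rays form the complement of a countable set, and there the ratios $\eta_i/\eta_0$ depend continuously on $p_0$.

Thus $\beta$ is bounded and Borel, and it satisfies (6) and (S1)–(S3).

*Step 2: limits of chords.* Normalize each chord so that $|\eta|+|\eta'|=1$. Let $\mathcal K$ be the closure of the set of quadruples $(p,p',\eta,\eta')$. We claim that (6) holds on all of $\mathcal K$.

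A nondegenerate limit of chords is a segment in $\overline\Omega$, and any boundary point in its interior is singular. No chord joins two singular points. So the segment is either one chord, for which (6) is known, or two chords joined at a singular point. In the second case Step 1 gives
$$
\eta'\beta(p')>0>\eta\beta(p).
$$

Chords can shrink to a point only at a singular point. Consider a short chord with direction $\partial_y$ near a critical point. The critical point lies between its endpoints on the boundary, so $\eta'$ and $-\eta$ have the sign of $x''y'$. This is the sign of $\beta$ prescribed by (S1). Near a corner, a short chord joins the two sides. Then (S2) prescribes $\beta x'>0$ on the upper side and $\beta x'<0$ on the lower side.

In both cases the two terms of (6) are nonnegative in the limit. They are not both zero, because $|\eta|+|\eta'|=1$. The other directions are symmetric, and the claim follows.

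*Step 3: a smooth solution.* Add to $\mathcal K$ finitely many quadruples $(p,p,0,\pm1)$ that encode (S1)–(S3). The left side of (6) defines a linear map $C(E)\to C(\mathcal K)$.

Suppose its range contains no strictly positive function. By Hahn–Banach, some probability measure $\mu$ on $\mathcal K$ annihilates the range. The signed measure $\int(\eta'\delta_{p'}-\eta\delta_p)\,d\mu$ on $E$ is then zero. But its integral against our Borel function is positive, a contradiction. So there is a continuous solution, and by uniform approximation a smooth one.

Multiply this solution by a smooth function $0\le\chi\le1$ on $E$ that equals $1$ outside small neighbourhoods of the corners and vanishes exactly at the corners, to first order. Then (6) still holds for every chord. Indeed, an affected chord is either short or close to a chord issuing from a corner. In the first case both terms of (6) are positive. In the second, oriented away from the corner, (S3) gives $\eta'\beta(p')>\max(0,\eta\beta(p))$, and $\chi(p')=1$.

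The field $\beta t$ now vanishes at the corners, so it extends smoothly to the plane. For any extension, (S1) gives $a_y=\beta x''/y'>0$ where $x'=0$, and $b_x>0$ where $y'=0$.

At a corner, $DX$ has eigenvectors $(1,\alpha)$ and $(1,-\alpha')$ with $\alpha,\alpha'>0$. By (S2), the eigenvalues satisfy $\mu_+>0>\mu_-$. Therefore
$$
a_y=\frac{\mu_+-\mu_-}{\alpha+\alpha'}>0,\qquad b_x=\alpha\alpha'a_y>0 .
$$

*Step 4: the interior.* At smooth boundary points with $x'\ne0$, the value of $a_y$ can be prescribed freely. A partition of unity therefore gives an extension $\tilde a$ of $\beta x'$ with $\tilde a_y>0$ on $\partial\Omega$.

Fix $x_0$. On each of the finitely many chords in $\{x=x_0\}$, the function $\tilde a$ increases near both ends and is larger at the upper end. So there is a smooth function $\gamma(y)$, compactly supported in these open chords, with $\partial_y(\tilde a+\gamma)>0$ on $\overline\Omega\cap\{x=x_0\}$. For $x$ near $x_0$ this inequality persists, and $\gamma(y)$ still vanishes on $\partial\Omega$.

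Take a finite partition of unity in $x$ alone and set $a=\tilde a+\sum_i\chi_i(x)\gamma_i(y)$. Construct $b$ in the same way. The resulting field is tangent to the sides and zero at the corners, so its flow preserves $\Omega$. ∎

## 3. The positive commutator

In case (I), take $X$ from Proposition 4. In case (III), it is given.

In case (II), apply Proposition 4 to the planar section, and average the field with its reflection in the axis. The averaged field has odd radial component and even vertical component. By Whitney's theorem on even functions, it defines a smooth axisymmetric field $X$ on $\mathbb R^3$, tangent to $\partial\Omega$.

Let $\Phi_t$ be the flow of $X$, and put
$$
W_tu=\Big(\frac{D\Phi_t\,u}{\det D\Phi_t}\Big)\circ\Phi_{-t},\qquad W_t^*g=D\Phi_t^T\,(g\circ\Phi_t).
$$
The group $W_t$ preserves compact support and the divergence condition, and in case (II) also the azimuthal number. It is strongly continuous on $H$ and on $V$. For $g\in H^1(\Omega)$, the curve $W_t^*g$ is differentiable in $L^2$, with derivative at $t=0$
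$$
Zg=(X\cdot\nabla)g+DX^Tg .
$$

After a change of variables, $\ell(W_tu,W_tv)$ is a differential form in $u,v$ whose coefficients are smooth in $t$. Its first two derivatives at $t=0$ satisfy
$$
|\dot\ell(u,v)|+|\ddot\ell(u,v)|\le C\|u\|_\nu\|v\|_\nu,\qquad \|u\|_\nu^2:=\|u\|^2+\nu\|\nabla u\|^2,\tag{7}
$$
uniformly for $\omega$ near $\lambda$ and $0\le\nu\le1$. For $(\omega,\nu)=(\lambda,0)$ we have $\dot\ell(u,v)=\langle\dot Mu,v\rangle$. Define
$$
\ell_\varepsilon=\ell+i\varepsilon\dot\ell .
$$

**Lemma 5.** *Let $\varepsilon\ge0$, $f,g\in H^1(\Omega)$ and $u,v\in\mathcal H$. Suppose that $\ell_\varepsilon(u,\cdot)=\langle f,\cdot\rangle$ and $\ell_\varepsilon(\cdot,v)=\langle\cdot,g\rangle$ on $\mathcal H$. Then*
$$
(\dot\ell+i\varepsilon\ddot\ell)(u,v)=\langle u,Zg\rangle+\langle Zf,v\rangle .
$$

*Proof.* Write $\ell_\varepsilon^t=\ell_\varepsilon(W_t\cdot,W_t\cdot)$. Then
$$
(\ell^t_\varepsilon-\ell_\varepsilon)(u,W_{-t}v)=\ell_\varepsilon(W_tu,v)-\ell_\varepsilon(u,W_{-t}v)=\langle u,W_t^*g\rangle-\langle W_{-t}^*f,v\rangle .
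$$
Both sides vanish at $t=0$. Divide by $t$ and let $t\to0$. ∎

Let $A=\Pi M$, a bounded self-adjoint operator on $H$.

**Lemma 6.** *There is no sequence $u_k\in H$ such that*
$$
\|u_k\|=1,\qquad u_k\rightharpoonup0,\qquad Au_k\to0,\qquad \limsup\,\langle\dot Mu_k,u_k\rangle\le0 .
$$

*Proof.* In case (I), $\dot M>0$ by (5). In the other cases, suppose such a sequence exists. Write $Mu_k=Au_k+\nabla p_k$, with $p_k$ of mean zero. Then $p_k\rightharpoonup0$ in $H^1$, so $p_k\to0$ in $L^2$. For every $\phi\in C^\infty(\overline\Omega)$,
$$
\langle\phi Mu_k,u_k\rangle=-\langle p_k\nabla\phi,u_k\rangle+o(1)\to0 .\tag{8}
$$
In case (III) this contradicts (4).

In case (II),
$$
M^{-1}=N+\frac{i}{1-\lambda^2}\,e\times{},\qquad N=-\frac{\lambda}{1-\lambda^2}(I-e\otimes e)+\frac1\lambda\, e\otimes e .
$$
On a meridional plane, $N=(M')^{-1}$. Put $\xi_k=\nabla p_k$, so that $u_k=M^{-1}\xi_k+o(1)$ in $L^2$. Pass to a subsequence such that, for every continuous matrix function $Q$, the measures with density $Q\xi_k\cdot\bar\xi_k$ converge to a measure $\mu(Q)$ on $\overline\Omega$.

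Then $\mu(I)\ne0$, and $\mu(M^{-1})=0$ by (8). It follows that
$$
\lim\,\langle\dot Mu_k,u_k\rangle=\int d\mu(Q_0),\qquad Q_0=DX\,M^{-1}+M^{-1}DX^T .
$$

Away from the axis, the azimuthal component of $\xi_k$ is $imp_k$ divided by the distance to the axis. It tends to zero locally in $L^2$, so only meridional vectors contribute there. Let $\operatorname{div}'$ be the planar divergence. For meridional $\xi$, the vector $DX^T\xi$ is meridional and $e\times\xi$ is azimuthal. Hence
$$
\big(Q_0-(\operatorname{div}'X)M^{-1}\big)\xi\cdot\bar\xi=\dot M'N\xi\cdot\overline{N\xi}\ge c|\xi|^2,
$$
where $\dot M'>0$ is the planar matrix in (5). Thus $\mu(Q_0)\ge c\mu(I)$ away from the axis.

On the axis, $DX=\operatorname{diag}(s,s,s')$, and $\dot M'>0$ gives $s'>s$. There
$$
Q_0=2sM^{-1}+2\lambda^{-1}(s'-s)\,e\otimes e,
$$
so $\mu(Q_0)\ge c\mu(e\otimes e)$ on the axis. Since $\int d\mu(Q_0)\le0$, the measure $\mu(I)$ is supported on the axis, and $e\cdot\xi_k\to0$ in $L^2$.

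Where the axis meets $\partial\Omega$, the normal is $\pm e$. So there is a smooth field $\zeta$ that equals $e$ on the axis and is normal to $\partial\Omega$ along the boundary. Integration by parts gives
$$
\int\zeta\cdot(\nabla p_k\times\nabla\bar p_k)=\int p_k\operatorname{curl}\zeta\cdot\nabla\bar p_k\to0 .
$$
Because $\mu(I)$ is supported on the axis, this implies $\langle e\times\xi_k,\xi_k\rangle\to0$. Since $\mu(M^{-1})=0$, we get $\langle N\xi_k,\xi_k\rangle\to0$. But $N$ is negative definite on horizontal vectors and $e\cdot\xi_k\to0$. So $\xi_k\to0$, contradicting $\mu(I)\ne0$. ∎

**Eigenfrequencies.** If $\omega$ is real and $\Pi M_\omega u=0$, Lemma 5 with $\varepsilon=\nu=0$ gives $\dot\ell(u,u)=0$. Hence $|\langle\dot Mu,u\rangle|\le C|\omega-\lambda|\|u\|^2$. In case (I), this forces $u=0$ for $\omega$ near $\lambda$.

In general, eigenvectors with distinct positive frequencies are orthogonal. An infinite sequence of eigenfrequencies tending to $\lambda$ would therefore contradict Lemma 6. This proves the first assertion of Theorem 1.

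From now on, $A$ is injective. There are then $c>0$ and $C_0\ge0$ such that
$$
\langle\dot Mu,u\rangle+C_0\|Au\|^2\ge c\|u\|^2\qquad(u\in H).\tag{9}
$$
Otherwise there are unit vectors with $\langle\dot Mu_k,u_k\rangle+k\|Au_k\|^2\le1/k$. They satisfy $Au_k\to0$, so $u_k\rightharpoonup0$ by injectivity. This contradicts Lemma 6.

The operator $A$ does not preserve the no-slip condition. The next lemma provides a substitute.

**Lemma 7.** *For $0\le\nu\le1$ there is an operator $B:H\to\mathcal H$, self-adjoint on $H$, such that, uniformly in $\nu$,*
$$
\|Bu\|_\nu\le C\|u\|,\qquad \langle\dot Mu,u\rangle+\operatorname{Re}\langle Mu,BAu\rangle\ge c\|u\|^2-C\nu\|\nabla u\|^2\quad(u\in\mathcal H).
$$

*Proof.* In case (I), take $B=0$. Otherwise $\Omega$ is smooth. Let $S$ be the Stokes operator, defined by the form $\|\nabla u\|^2$ on $V$, and take $B=C_0(1+\nu S)^{-1}$. The first bound follows from the spectral theorem.

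The domain of $S^{1/8}$ is $H\cap H^{1/4}(\Omega)$, with equivalent norms [FM, F]. The projection $\Pi$ is bounded on $L^2$ and on $H^1$, hence on $H^{1/4}$. Since $1-(1+\nu S)^{-1}\le(\nu S)^{1/4}$,
$$
C_0\|Au\|^2-\langle Au,BAu\rangle\le C\nu^{1/4}\|u\|^2_{H^{1/4}}\le C\|u\|^{3/2}\big(\nu^{1/2}\|\nabla u\|\big)^{1/2}.
$$
Young's inequality and (9) give the second bound. ∎

## 4. Proof of Theorem 1

### 4.1. The differential inequality

By (3), (7) and Lemma 7,
$$
\begin{aligned}
\operatorname{Im}\ell_\varepsilon(u,u-i\varepsilon BAu)
&=\operatorname{Im}\ell(u,u)+\varepsilon\operatorname{Re}\big[\dot\ell(u,u)+\ell(u,BAu)\big]+O(\varepsilon^2)\|u\|_\nu^2\\
&\ge(1-C\varepsilon)\nu\|\nabla u\|^2+\varepsilon(c-Cr-C\varepsilon)\|u\|^2-C\varepsilon\nu^{1/2}\|\nabla u\|\|u\| .
\end{aligned}
$$
Fix $r$ and $\varepsilon_0$ small. For $(\omega,\nu)\in\mathcal U$ and $0<\varepsilon\le\varepsilon_0$ we obtain
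$$
\operatorname{Im}\ell_\varepsilon(u,u-i\varepsilon BAu)\ge c\big(\varepsilon\|u\|^2+\nu\|\nabla u\|^2\big).\tag{10}
$$
The same computation gives the same lower bound for $\operatorname{Im}\ell_\varepsilon(u+i\varepsilon BAu,u)$.

Thus the operator defined by $\ell_\varepsilon$ and its adjoint are both bounded below, so it is invertible. Define $G_\varepsilon:L^2\to\mathcal H$ by $\ell_\varepsilon(G_\varepsilon f,\cdot)=\langle f,\cdot\rangle$. Its $L^2$ adjoint satisfies $\ell_\varepsilon(\cdot,G_\varepsilon^*f)=\langle\cdot,f\rangle$. For $w=G_\varepsilon f$ or $w=G_\varepsilon^*f$, the two lower bounds give
$$
\varepsilon\|w\|^2+\nu\|\nabla w\|^2\le C\big(|\operatorname{Im}\langle G_\varepsilon f,f\rangle|+\varepsilon\|f\|^2\big).\tag{11}
$$
In particular, $\|G_\varepsilon\|\le C/\varepsilon$.

Let $\|f\|_{\mathcal B}=1$. Extend $f$ to $\mathbb R^n$ with Besov norm at most $2$, and put $f_\varepsilon=\chi(\varepsilon D)f|_\Omega$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Set
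$$
k(\varepsilon)=\varepsilon^{-1/2}\big(\|f_\varepsilon\|_{H^1}+\|\partial_\varepsilon f_\varepsilon\|\big).
$$
The dyadic piece $f_j$ of frequency $2^j$ contributes at most $C\varepsilon^{-1/2}2^j\|f_j\|$, and only when $\varepsilon\le C2^{-j}$. Therefore
$$
\int_0^{\varepsilon_0}k(\varepsilon)\,d\varepsilon\le C\sum_j2^{j/2}\|f_j\|\le C.
$$

Put $F(\varepsilon)=\langle G_\varepsilon f_\varepsilon,f_\varepsilon\rangle$, $u=G_\varepsilon f_\varepsilon$ and $v=G_\varepsilon^*f_\varepsilon$. Differentiating and using Lemma 5, we find
$$
\begin{aligned}
F'&=\langle\partial_\varepsilon f_\varepsilon,v\rangle+\langle u,\partial_\varepsilon f_\varepsilon\rangle-i\dot\ell(u,v)\\
&=\langle\partial_\varepsilon f_\varepsilon,v\rangle+\langle u,\partial_\varepsilon f_\varepsilon\rangle-i\langle Zf_\varepsilon,v\rangle-i\langle u,Zf_\varepsilon\rangle-\varepsilon\ddot\ell(u,v).
\end{aligned}
$$
By (7) and (11),
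$$
|F'|\le Ck(\varepsilon)\big(|\operatorname{Im}F|+\varepsilon\big)^{1/2}+C\big(|\operatorname{Im}F|+\varepsilon\big).\tag{12}
$$
We have $|F(\varepsilon_0)|\le C$, so Gronwall's inequality gives $|F|\le C$. Then $|F'|\le C(k+1)$. Hence $F(\varepsilon)$ converges as $\varepsilon\to0$, **uniformly on $\mathcal U$**. When $\nu+\operatorname{Im}\omega>0$, the form $\ell$ is invertible and the limit is $\langle R(\omega,\nu)f,f\rangle$.

### 4.2. Parts (a) and (b)

By polarization, $\|Rf\|_{\mathcal B^*}\le C\|f\|_{\mathcal B}$. For $u=Rf$, inequality (3) then gives
$$
\operatorname{Im}\omega\|u\|^2+\nu\|\nabla u\|^2\le C\|f\|^2_{\mathcal B}.
$$
For $u\in V$, interpolation gives $\|u\|_{\mathcal B}\le C\|u\|^{1/2}\|\nabla u\|^{1/2}$. Since $\|u\|^2\le\|u\|_{\mathcal B^*}\|u\|_{\mathcal B}$, we get
$$
\|u\|^3\le C\|u\|_{\mathcal B^*}^2\|\nabla u\| .\tag{13}
$$
Thus $\|u\|\le C\nu^{-1/6}\|f\|_{\mathcal B}$, which completes (a).

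For (b), by uniform convergence and polarization, it suffices to show that $F(\varepsilon)$ is continuous on $\mathcal U$ for each fixed $\varepsilon>0$. This is clear where $\nu>0$.

Suppose $(\omega_j,\nu_j)\to(\omega,0)$, and let $u_j$ be the corresponding solutions $G_\varepsilon f_\varepsilon$. By (11), the $u_j$ are bounded in $H$ and $\nu_j\|\nabla u_j\|\to0$. Every weak limit therefore solves the equation with parameters $(\omega,0)$ for test fields in $V$. By density, it does so for test fields in $H$. That solution is unique, so $u_j$ converges weakly to it. This proves continuity.

Finally, $R(\omega,0)$ equals $\omega(\omega^2-\Pi\,e\otimes e)^{-1}\Pi$ or $(\omega+i\Pi\,e\times{})^{-1}\Pi$. Absolute continuity follows from Stone's formula.

### 4.3. Part (d)

Every step in the proof of (a) also applies to $R^*$. By duality, $u=Rf$ satisfies $\|u\|_{\mathcal B^*}\le C\nu^{-1/6}\|f\|$. Also $\nu\|\nabla u\|^2\le\|f\|\|u\|$. Inserting both in (13) gives
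$$
\|u\|^{5/2}\le C\nu^{-5/6}\|f\|^{5/2}.
$$
This is the upper bound. A Neumann series about $\operatorname{Re}\omega$ extends it to $\operatorname{Im}\omega\ge-c\nu^{1/3}$.

For the lower bound, choose a real phase $\sigma$ such that $\xi=\nabla\sigma\ne0$ and $v=M^{-1}\xi$ satisfy $v\cdot\xi=0$. In cases (I) and (III), take $\sigma$ linear. In case (II), take it linear in the meridional coordinates. Let $0\ne\chi\in C_c^\infty(\Omega)$. In case (II), take $\chi$ supported away from the axis, with azimuthal dependence $e^{im\varphi}$. The field
$$
(u_k)_l=\frac1{ik}\sum_j\partial_j\Big(\frac{v_l\xi_j-v_j\xi_l}{|\xi|^2}\,\chi e^{ik\sigma}\Big)=v_l\chi e^{ik\sigma}+O(k^{-1})
$$
lies in $V$. For large $k$,
$$
Mu_k=\nabla\big((ik)^{-1}\chi e^{ik\sigma}\big)+f_k,\qquad \|f_k\|\le C/k,\qquad \|u_k\|\asymp1 .\tag{14}
$$
Thus $u_k=R(\lambda,\nu)(f_k-i\nu\Delta u_k)$, and this force has norm $O(k^{-1}+\nu k^2)$. Take $k$ to be a large constant times $\nu^{-1/3}$.

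### 4.4. Part (c)

The convergence of $D_\nu$ follows from (b). The form $D_0$ is bounded and nonnegative, so its zero set is a closed subspace. For the rest of this subsection, $\nu=0$.

Suppose $Au_0=\Pi f$ with $u_0\in H$. For $\omega=\lambda+i\tau$,
$$
R(\omega,0)f=u_0-R(\omega,0)(M_\omega-M)u_0 .
$$
By (3), this is bounded in $H$ as $\tau\downarrow0$. Therefore $\operatorname{Im}\langle f,R(\omega,0)f\rangle=O(\tau)$, and $D_0(f)=0$.

Conversely, let $f\in H^1$ with $D_0(f)=0$. Sections 4.1 and 4.2 apply equally to the constant family $f_\varepsilon=f$, for which $k\le C\varepsilon^{-1/2}$. Take $\omega=\lambda$ and let $Y(\varepsilon)=\sup_{(0,\varepsilon]}|\operatorname{Im}F|$. Integrating (12) from $0$ gives
$$
Y\le C\varepsilon^{1/2}(Y+\varepsilon)^{1/2}+C\varepsilon,
$$
so $Y\le C\varepsilon$. By (11), $G_\varepsilon f$ is bounded in $H$. A weak limit solves $Au_0=\Pi f$.

It remains to show that $D_0\not\equiv0$. Suppose otherwise. Then $T=A^{-1}\Pi$ is defined on all of $H^1(\Omega)$, and $T:H^1\to H$ is bounded by the closed graph theorem.

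Let $f\in C^\infty(\overline\Omega)$ with $\|f\|=1$. For $|t|\le1$, put
$$
f_t=W_t^*f,\qquad u_t=Tf_t,\qquad z(t)=\langle u_t,f_t\rangle\in\mathbb R .
$$
Then $\|f_t\|\le C$ and $|z|\le C\|u_t\|$. By Lemma 5 and (9),
$$
z'=2\operatorname{Re}\langle u_t,Zf_t\rangle=\langle\dot Mu_t,u_t\rangle\ge c\|u_t\|^2-C\ge c'z^2-C,
$$
with constants independent of $f$. If $|z(0)|$ were large, this inequality would force blow-up in $[-1,1]$, forwards or backwards. So $|z(0)|\le C'$.

By polarization, $\|Tf\|\le C\|f\|$ for all smooth $f$. This contradicts (14), where $Tf_k=u_k$.

**Remark.** Sections 4.1 and 4.2 apply unchanged to $M_\omega+i\kappa I$, with $\kappa\ge0$ small. So linear friction $-\kappa u$, alone or together with viscosity, gives the same limiting dissipation $D_0$, as predicted in [O].

### 4.5. Part (e)

Normalize $\|f\|_{\mathcal B}=1$. The unforced equations generate a contraction semigroup $e^{s\mathcal A}$, on $H\oplus L^2$ or on $H$. Let $\mathbf f$ be the forcing vector, $(-i\Pi f,0)$ or $-i\Pi f$, and put $U_\omega=(-i\omega-\mathcal A)^{-1}\mathbf f$. Its velocity component is $R(\omega,\nu)f$, and in the stratified case $\theta=u\cdot e/(i\omega)$. We have
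$$
U(s)=e^{-i\lambda s}U_\lambda-e^{s\mathcal A}U_\lambda .
$$
In particular, $\|U(s)\|\le2\|U_\lambda\|\le C\nu^{-1/6}$.

We apply Plancherel's theorem on the line $\operatorname{Im}\omega=1/t$. Contractivity gives $\int\|U_\omega\|^2\,d\operatorname{Re}\omega\le Ct$. On the part of the line where $|\omega-\lambda|\le r$, parts (a) and (d) and the resolvent identity give
$$
\|U_\omega\|^2\le Ct,\qquad \|U_\omega-U_\lambda\|\le C\nu^{-1/6}\min\big(1,\nu^{-1/3}|\omega-\lambda|\big).
$$

The Fourier–Laplace transform of $e^{s\mathcal A}U_\lambda$ is $(U_\omega-U_\lambda)/(i(\omega-\lambda))$. Since $\|e^{s\mathcal A}U_\lambda\|$ is nonincreasing,
$$
t\|e^{t\mathcal A}U_\lambda\|^2\le C\int\frac{\|U_\omega-U_\lambda\|^2}{|\omega-\lambda|^2}\,d\operatorname{Re}\omega\le C(\nu^{-2/3}+t).
$$

The transform of $U$ is $iU_\omega/(\omega-\lambda)$, so $\int_0^t\|U(s)\|^2ds\le C(t^2+t)$. Contractivity also gives $\|U(t)\|\le\|U(s)\|+\|U(t-s)\|$. Squaring and averaging over $s\in[0,t]$ yields $\|U(t)\|^2\le C(1+t)$. This completes the proof of Theorem 1. ∎

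## 5. Proof of Theorem 2

### 5.1. The spherical shell

The section is an annulus, and the two families of chords meet at the angle $\gamma=2\arcsin\lambda$. The two reflections of the annulus that exchange the families generate a group acting simply transitively on the four oriented directions. We pass to the quotient by this group.

A chord leaving the outer circle is described by its signed distance $\sin\phi$ from the centre, with $|\phi|\le\pi/2$. We regard $\phi$ as a point of $\mathbb R/\pi\mathbb Z$. A chord that meets the inner circle has signed distance $\frac12\sin\psi$. Thus
$$
\phi=\Lambda(\psi):=\arcsin\big(\tfrac12\sin\psi\big),\qquad |\psi|\le\pi/2 .
$$

To compute the reflections, let the incoming direction be $(1,0)$ and the other family be parallel to $(\cos\gamma,\sin\gamma)$. The point of reflection is $(\cos\phi,\sin\phi)$ on the outer circle, or $\frac12(-\cos\psi,\sin\psi)$ on the inner circle. In the quotient, the new signed distances are respectively
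$$
\operatorname{sgn}\big(\cos(\phi-\gamma)\big)\sin(\phi-\gamma),\qquad \tfrac12\operatorname{sgn}\big(\cos(\psi+\gamma)\big)\sin(\psi+\gamma).
$$
So the reflections are $\phi\mapsto\phi-\gamma$ and $\psi\mapsto\psi+\gamma$, modulo $\pi$.

Put $\alpha=\pi/6$, $\beta=\arcsin(\frac12\cos\gamma)$ and $J=[-\alpha,\alpha]$. The return map to the outer circle is $T=P-\gamma$, where $P$ is the identity outside $J$ and
$$
P(\Lambda(\psi))=\Lambda(\psi+\gamma\bmod\pi).
$$
The map $P$ is increasing from $J_1=(-\alpha,\beta)$ onto $(-\beta,\alpha)$, and from $J_2=(\beta,\alpha)$ onto $(-\alpha,-\beta)$. Chords arriving at inner critical points have $\phi\in\{\pm\alpha,\beta\}$. Chords leaving them have $\phi\in\{\pm\alpha,-\beta\}$.

The derivative $\Lambda'$ is strictly decreasing in $|\psi|$. So $|P-\mathrm{id}|$ has exactly one critical point on each $J_i$, and it is a maximum. The values are:

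| Function | Value at both ends | Maximum |
|---|---|---|
| $P-\mathrm{id}$ on $J_1$ | $\alpha-\beta$ | $2\arcsin(\lambda/2)>0.56$ |
| $\mathrm{id}-P$ on $J_2$ | $\alpha+\beta$ | $2\arcsin(\frac12\sqrt{1-\lambda^2})>0.82$ |

For $0.56\le\lambda\le0.57$ we have $1.188<\gamma<1.214$ and $0.175<\beta<0.188$. Put
$$
\epsilon_1=(3\gamma-\pi)-(\alpha-\beta),\qquad \epsilon_2=(\pi-2\gamma)-(\alpha+\beta).
$$
Then
$$
0<\epsilon_2<0.07<\epsilon_1,\qquad 3\gamma-\pi<0.51,\qquad \pi-2\gamma<0.77 .
$$
Consider the increasing maps
$$
g_1=P-(3\gamma-\pi)\ \text{ on }J_1,\qquad g_2=P+(\pi-2\gamma)\ \text{ on }J_2.
$$
By the table, each has exactly two fixed points, both hyperbolic. The fixed point $s_i$ nearer to $\beta$ is attracting. Since $g_1(\beta-)=\beta-\epsilon_1$ and $g_2(\beta+)=\beta+\epsilon_2$, we have
$$
K:=[\beta-\epsilon_1,\beta+\epsilon_2]\subset(s_1,s_2).
$$

The translates $J+k\gamma$, $0\le k\le4$, cover the circle, so every orbit meets $J$. The first return to $J$ of the rotation by $-\gamma$ is
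$$
\varrho(\phi)=\begin{cases}
\phi+(\pi-2\gamma),&\phi\le-\beta-\epsilon_2\quad\text{(two steps)},\\
\phi-(3\gamma-\pi),&\phi\ge-\beta+\epsilon_1\quad\text{(three steps)},\\
\phi+2\beta+\epsilon_2-\epsilon_1\in K,&\text{otherwise (five steps)}.
\end{cases}
$$
The first return map of $T$ is $\varrho\circ P$. On $J_i$ it equals $g_i$ whenever the value of $g_i$ lies in $J$, and otherwise its value lies in $K$. Points of $K\setminus\{\beta\}$ converge to $s_1$ or $s_2$.

Hence $T$ has four periodic orbits, all hyperbolic. Every orbit either converges to one of them or ends at an inner critical point. The orbits leaving inner critical points first return to
$$
\varrho(\alpha)=\beta-\epsilon_1,\qquad \varrho(-\alpha)=\beta+\epsilon_2,\qquad \varrho(-\beta)=\beta+\epsilon_2-\epsilon_1 .
$$
These points lie in $K\setminus\{\beta\}$, so the orbits never meet an inner critical point again.

An outer critical point corresponds to the chord of length zero, $\phi=\pi/2$. The map $T$ is smooth there, and the orbit goes on to retrace the ray. A ray from an inner to an outer critical point would thus return to the inner one, which we have excluded. A ray joining two outer critical points would give a periodic orbit equal to its own time reversal. Its multiplier would be $1$, which is also excluded.

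So the annulus is Morse–Smale. Eigenfrequencies are locally finite by Theorem 1, hence finite in the compact interval. ∎

### 5.2. Three-dimensional stratified tanks

Let $x,y$ be ray coordinates in a vertical plane, and let $s$ be the perpendicular horizontal coordinate. Then $Mv\cdot v=2x(v)y(v)+\lambda s(v)^2$.

We will construct a smooth planar domain $\Omega_0$ with defining function $\rho$, positive inside, and a field $X=(a,b)$ with $X\rho=h\rho$, such that on $\overline{\Omega}_0$
$$
a_y>0,\qquad b_x>0,\qquad \Gamma:=h-\operatorname{div}X+2\sqrt{a_yb_x}>0 .\tag{15}
$$

Assume this is done, and put
$$
\Omega=\{(x,y,s):(x,y)\in\Omega_0,\ s^2<\kappa^2\rho\},\qquad \tilde X=X+\tfrac12hs\,\partial_s .
$$
The domain $\Omega$ is smooth. The field $\tilde X$ is tangent to its boundary, because $\tilde X(\kappa^2\rho-s^2)=h(\kappa^2\rho-s^2)$.

Let $w=(2-\epsilon)\sqrt{a_yb_x}$, with $\epsilon>0$ small. The quadratic form of $M\,D\tilde X+D\tilde X^TM+(w-\operatorname{div}X)M$ is
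$$
2a_y\,y(v)^2+2b_x\,x(v)^2+2w\,x(v)y(v)+\lambda(h-\operatorname{div}X+w)\,s(v)^2+O(\kappa)|v|^2 .
$$
By (15), it is positive definite for small $\kappa$. So $\tilde X$ is an escape field. Condition (4) persists when $\Omega$ and $\tilde X$ are moved by a smooth diffeomorphism $C^2$-close to the identity. It remains to arrange (15).

*Step 1: a field with five zeros.* For small $\delta>0$, put
$$
\rho=1-x^2-y^2+4\delta xy(x^2-y^2),\qquad Y=(x-x^3+\delta y,\ -y+y^3+\delta x).
$$
Let $\Omega_0$ be the component of $\{\rho>0\}$ close to the unit disc. Expansion gives
$$
Y\rho=h\rho+\delta^2E,\qquad h=-2(x^2-y^2)-4\delta xy\rho,
$$
where $E$ is a polynomial in $x,y,\delta$. Let $\chi\ge0$ be a fixed cutoff, equal to $1$ near the unit circle and to $0$ near the origin. Set
$$
X=Y-\delta^2\chi E\,\frac{(\rho_x,\rho_y)}{\rho_x^2+\rho_y^2}.
$$
Then $X$ is tangent to $\partial\Omega_0$. It satisfies $X\rho=h\rho$ after an $O(\delta^2)$ change in $h$. Both $a_y$ and $b_x$ equal $\delta+O(\delta^2)$, so they are positive.

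At $\delta=0$ there are five zeros near the closed disc, all nondegenerate: the origin, $(\pm1,0)$ and $(0,\pm1)$. The last four are simple zeros of the boundary field. So for small $\delta$, the zeros of $X$ in $\overline\Omega_0$ are the origin and four boundary points. At the origin $h=\operatorname{div}X=0$, so $\Gamma>0$ there.

At a boundary zero, $d\rho\circ DX=h\,d\rho$. This implies
$$
(2h-\operatorname{div}X)\rho_x\rho_y=a_y\rho_x^2+b_x\rho_y^2>0 .
$$
The pair $(h,\operatorname{div}X)$ is close to $\pm(2,3)$ there. Hence $\rho_x\rho_y$ has the sign of $h$. Fix $\delta$.

*Step 2: positivity at all zeros.* Add to $X$ the field
$$
\chi\,\sigma(\rho)\,(\rho_y,\rho_x),\qquad \sigma(t)=\varepsilon\tanh(Lt/\varepsilon).
$$
This changes $a_y$ and $b_x$ by nonnegative terms plus $O(\varepsilon)$.

The boundary zeros are unchanged. At each of them, $h$ and $\operatorname{div}X$ both change by $2L\rho_x\rho_y$, while now $\sqrt{a_yb_x}\ge L|\rho_x\rho_y|$. Choose $L$ so large that $\Gamma>0$ at these points.

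Then choose $\varepsilon$ so small that $a_y,b_x>0$ and all zeros lie near the old ones. Near the origin nothing has changed. Near a boundary zero, the new $X\rho$ is the old one plus $2\sigma(\rho)\rho_x\rho_y$. For $\rho>0$ these two terms are nonzero and have the same sign, so no new zero appears. Thus $\Gamma>0$ at every zero of $X$.

*Step 3: positivity everywhere.* Along an orbit of $X$,
$$
\frac d{dt}(ab)=(\operatorname{div}X)\,ab+a_yb^2+b_xa^2 .
$$
So $ab$ vanishes at most once on a nonconstant orbit. The coordinates $x(t)$ and $y(t)$ are therefore eventually monotone, and the orbit converges to a zero. This is the classical argument for planar cooperative systems.

It follows that every invariant probability measure is supported on the zeros, so $\Gamma$ has positive integral against it. Hence, for some $T>0$,
$$
\Gamma_T:=\frac1T\int_0^T\Gamma\circ\Phi_t\,dt>0\quad\text{on }\overline\Omega_0 .
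$$
Otherwise, a limit of averages over long orbit segments would be an invariant measure with nonpositive integral.

Put $\vartheta=\int_0^T(1-t/T)\,\Gamma\circ\Phi_t\,dt$, so that $X\vartheta=\Gamma_T-\Gamma$. Replacing $\rho$ by $e^\vartheta\rho$ replaces $h$ by $h+X\vartheta$, and so replaces $\Gamma$ by $\Gamma_T$. This gives (15). ∎

## 6. Proof of Theorem 3

Write $\nabla^\perp\phi=\phi_y\partial_x-\phi_x\partial_y$, and let $\operatorname{curl}$ be its formal adjoint. Then
$$
M\nabla^\perp\phi=\phi_y\nabla y-\phi_x\nabla x,\qquad \operatorname{curl}M\nabla^\perp\phi=2\phi_{xy}.\tag{16}
$$
Let $d$ be the distance to $\partial\Omega$. We use a boundary corrector of the kind introduced by Kato [K].

**Lemma 8.** *Let $\nu$ be small and $\delta=\nu^{1/2}$. Let $\phi\in H^2\cap H^1_0$ vanish in a fixed neighbourhood of the corners, and suppose $\|\nabla\phi\|_{L^2(d<\delta)}\le N\delta^{1/2}$. Then*
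$$
|\langle Mu_\nu-f,\nabla^\perp\phi\rangle|\le C\big(\nu\|\phi\|_{H^2}+\nu^{3/4}N\big)\big(\|\nabla u_\nu\|+\|f\|_{H^1}\big).
$$

*Proof.* Put $\phi_\delta=\chi(d/\delta)\phi$, where $\chi\in C_c^\infty([0,1))$ equals $1$ near $0$. Poincaré's inequality in the normal direction gives
$$
\|\phi_\delta\|\le CN\delta^{3/2},\qquad \|\phi_\delta\|_{H^2}\le C\big(\|\phi\|_{H^2}+N\delta^{-1/2}\big).
$$
Testing (2) with $v=\nabla^\perp(\phi-\phi_\delta)\in V$ gives
$$
\langle Mu_\nu-f,\nabla^\perp\phi\rangle=\langle\operatorname{curl}(Mu_\nu-f),\phi_\delta\rangle-i\nu\langle\nabla u_\nu,\nabla v\rangle .
$$
The estimate follows. ∎

### 6.1. Part (a)

The upper bounds are in Theorem 1(a). For the lower bounds, we test the equation against a beam.

Choose a doubly infinite, nonclosed ray $(p_j)$ and a small boundary arc $I_0$ around $p_0$. Following the rays gives diffeomorphisms $g_j:I_0\to I_j$. Both ends of the ray are attracted to hyperbolic closed rays. So for small $I_0$, the strips of chords from $I_j$ to $I_{j+1}$ stay away from the singular points. On each end, the lengths $w_j=|I_j|$ are comparable to a decreasing geometric sequence. The chain rule and the summability of $w_j$ give $|g_j'|\asymp w_j$ and $|g_j''|\le Cw_j$.

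Take $\zeta\in C_c^\infty(I_0)$ with $\zeta(p_0)=1$. Let $\psi_j$ equal $\zeta\circ g_j^{-1}$ on $I_j$, be constant along the chords of the $j$th strip, and vanish on the rest of $\overline\Omega$. Then $\|\psi_j\|_{H^k}\le Cw_j^{1/2-k}$ for $k=0,1,2$. So
$$
\Psi=\sum_{j\in\mathbb Z}(-1)^j\psi_j
$$
converges in $L^2$.

For small $I_0$ we have $\Psi\ne0$. To see this, choose a point of the chord $p_0p_1$ that lies on no other chord of the ray and on no closed ray. If $I_0$ is small, all the other strips avoid a neighbourhood of this point.

For small $h>0$, choose $j_-<0<j_+$ with $w_{j_\pm}\asymp h$, and put
$$
\Psi_h=\sum_{j=j_-}^{j_+}(-1)^j\chi_j\psi_j .
$$
Here $\chi_j=1$ except on the two extreme strips. On those, $\chi_j$ has uniformly bounded derivatives, equals $1$ at the end attached to the rest of the beam, and equals $0$ at the free end. The boundary values cancel in pairs, so $\Psi_h\in H^2\cap H^1_0$.

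The $j$th strip meets $\{d<\delta\}$ in area $O(\delta w_j)$. Summing geometric series gives
$$
\|\Psi_h\|_{H^2}\le Ch^{-3/2},\qquad \|\nabla\Psi_h\|_{L^2(d<\delta)}\le Ch^{-1/2}\delta^{1/2}.
$$
By (16), $M\nabla^\perp\Psi_h=\pm\nabla\sum\chi_j\psi_j+O_{L^2}(h^{1/2})$. Gradients are orthogonal to $H$, so
$$
|\langle Mu_\nu,\nabla^\perp\Psi_h\rangle|\le Ch^{1/2}\|u_\nu\|.
$$

Take $h=L\nu^{1/3}$ with $L\ge1$. Lemma 8 and Theorem 1(a) give
$$
|\langle\operatorname{curl}f,\Psi_h\rangle|\le CL^{1/2}\nu^{1/6}\|u_\nu\|+C\big(L^{-3/2}+\nu^{1/12}\big)\|f\|_{H^1}.
$$
As $\nu\to0$, the left side tends to $|\langle\operatorname{curl}f,\Psi\rangle|$. This is nonzero outside a closed hyperplane of $H^1$. For such $f$, fixing $L$ large gives $\|u_\nu\|\ge c\nu^{-1/6}$. Then (13) gives $\|\nabla u_\nu\|\ge c\nu^{-1/2}$. ∎

### 6.2. Part (b)

Let $\gamma_1$ and $\gamma_2$ be the boundary involutions that preserve $x$ and $y$ respectively. Let $b_\lambda$ be their composition, with rotation number $\mathbf r(\lambda)\in(0,1)$. We use these facts from [DWZ, §§2.1–2.2]:

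* The involutions are smooth in the point and in $\lambda$, and with a suitable orientation $\partial_\lambda b_\lambda>0$.
* The function $\mathbf r$ is continuous and nondecreasing.
* On an interval where $\mathbf r$ is constant, almost every $\lambda$ is Morse–Smale.

So it remains to consider those $\lambda$ for which $\mathbf r(\lambda)$ is irrational.

Almost all of them have Diophantine rotation number. To see this, work on a compact interval of frequencies. There the lifts satisfy $\partial_\lambda b_\lambda^q\ge c>0$ for all $q\ge1$. Some point has displacement exactly $q\mathbf r(\lambda)$ under $b_\lambda^q$.

Hence, if $q$ is large and $0<|\mathbf r(\lambda)-p/q|<q^{-4}$, then $\lambda$ lies outside the interval $\mathbf r^{-1}(p/q)$ but within $Cq^{-3}$ of it. The measures of these sets are summable over $0\le p\le q$ and $q\ge1$. The Borel–Cantelli lemma gives the claim.

By the Herman–Yoccoz theorem [Y], a smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. Each $\gamma_j$ conjugates $b_\lambda$ to its inverse, so it preserves the unique invariant probability measure. In a suitable smooth coordinate $\vartheta\in\mathbb R/\mathbb Z$ we thus have
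$$
\gamma_1\vartheta=-\vartheta,\qquad \gamma_2\vartheta=\alpha-\vartheta,
$$
with $\alpha$ Diophantine. Apply the identity
$$
\sin2\pi n\vartheta=\frac{\cos2\pi n(\vartheta-\alpha/2)-\cos(\pi n\alpha)\cos2\pi n\vartheta}{\sin\pi n\alpha}
$$
to Fourier series. It shows that every smooth function on $\partial\Omega$ is the sum of a smooth $\gamma_1$-invariant function and a smooth $\gamma_2$-invariant function. By Whitney's theorem on even functions, it has the form $F(x)+G(y)$ with $F$ and $G$ smooth.

We can therefore correct any smooth solution of $2\psi_{xy}=\operatorname{curl}f$ to a smooth solution $\psi_f$ that vanishes on $\partial\Omega$. By (16), $w_f=\nabla^\perp\psi_f$ satisfies $Aw_f=\Pi f$.

Apply Lemma 8 with $\phi=\psi_g$. Since $A$ is self-adjoint,
$$
|\langle u_\nu-w_f,g\rangle|=|\langle Mu_\nu-f,w_g\rangle|\le C\nu^{3/4}\big(\|\nabla u_\nu\|+1\big).\tag{17}
$$
Take $g=f$. The number $\langle w_f,f\rangle$ is real, so
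$$
\nu\|\nabla u_\nu\|^2\le C\nu^{3/4}\big(\|\nabla u_\nu\|+1\big).
$$
Hence $\|\nabla u_\nu\|\le C\nu^{-1/4}$ and $D_\nu(f)=O(\nu^{1/2})$. Inserting this in (17) completes the proof. ∎
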